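\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\p}{\mathfrak{p}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Heegaard genus and singular surfaces in 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that the fundamental group of a closed, orientable, irreducible
3--manifold contains the group of a surface of genus $k$. We prove that
the manifold either contains an embedded incompressible surface of genus
at most $k$, or has Heegaard genus at most an absolute constant times
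$k$. No homology is required, so the theorem applies in towers of
rational homology spheres. It shows, for instance, that a congruence
arithmetic hyperbolic 3--manifold is Haken unless every surface subgroup
has genus at least proportional to the volume.
\end{abstract}

\maketitle

The work of Calegari--Dunfield \cite{CD} and Boston--Ellenberg \cite{BE}
settles a question of Cooper \cite[Problem 3.58]{Kirby} by means of a
tower of arithmetic hyperbolic $3$--manifolds in which
\begin{itemize}
\item the injectivity radius tends to infinity;
\item every level is a rational homology sphere.
\end{itemize}
Behind Cooper's question lies another, which remains open: must a
manifold of large injectivity radius be Haken? The tower shows that
rational homology will not always supply the surface. Singular
$\pi_1$--injective surfaces are always available, by Kahn--Markovic
\cite{KM}, and by Agol \cite{Agol} they become embedded in some finite
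cover. But that says nothing about a cover given in advance. This note
gives a way of passing from a singular surface to an embedded one without
leaving the manifold.

\begin{thm}\label{th:main}
There is an absolute constant $C$ with the following property. Let $M$ be
a closed, orientable, irreducible $3$--manifold, and suppose that
$\pi_1(M)$ contains the fundamental group of a closed orientable surface
of genus $k\geq 1$. Then either $M$ contains an incompressible surface of
genus at most $k$, or the Heegaard genus of $M$ is at most $Ck$.
\end{thm}

For $k=1$ this is the torus theorem, the exceptions being small Seifert
fibered spaces. The second alternative is needed in higher genus too,
since non-Haken hyperbolic manifolds contain surface groups. The earlier
results known to us that produce a surface of genus at most $k$ all
assume some homology. Gabai \cite{Gabai} does so when the singular
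surface is nonzero in $H_2(M,\Z)$. Agol--Culler--Shalen \cite{ACS} and
Culler--Shalen \cite{CS} do so, for hyperbolic $M$, when
$\dim H^1(M,\F_2)\geq\max(3k-1,6)$. The Heegaard genus is at least
$\dim H^1(M,\F_p)$ for every $p$, so Theorem~\ref{th:main} extends their
result to all primes, with a worse constant. The real gain is that the
Heegaard genus is often large when the homology is small. In the tower of
\cite{BE}, for example, $H^1(\,\cdot\,,\F_3)$ stays bounded, while the
Heegaard genus is proportional to the volume.

We do \emph{not} decide whether large injectivity radius forces a
manifold to be Haken. Theorem~\ref{th:main} shows that it would suffice
to find singular surfaces whose genus is small compared with the Heegaard
genus. We find such surfaces in one family of covers
(Corollary~\ref{co:gamma0}), but not in general.

The proof studies the image of a least area surface. If this image does
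not carry all of $\pi_1(M)$, we bound the genus of its outer boundary
using cohomology with coefficients in $\C^2$. The cocycle argument is a
finite-dimensional version of the one that Peterson and Thom \cite{PT}
use for $\ell^2$--Betti numbers. If the image does carry $\pi_1(M)$, we
enclose it in a submanifold with few handles. That step localizes the
argument of J{\o}rgensen and Thurston bounding topology by volume.

\medskip
\noindent{\bf Note}\quad Surfaces are closed and orientable throughout.
An \emph{incompressible surface} is embedded, $\pi_1$--injective and not
a sphere. We write $g(M)$ for the Heegaard genus of $M$.
\medskip

We begin with some facts about least area surfaces. Let $M=\HH^3/\Gamma$
be a closed orientable hyperbolic $3$--manifold, let $\Sigma$ be a
surface of genus $k\geq 2$, and let $H$ be the image of an injection
$\pi_1(\Sigma)\to\Gamma$. The corresponding homotopy class contains a map
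$f\colon\Sigma\to M$ of least area \cite{SY}. It is a real-analytic
minimal immersion, and its area is at most $4\pi(k-1)$ by the
Gauss--Bonnet theorem. Freedman, Hass and Scott \cite[\S\S2--5]{FHS} show
that $f$ lifts to a proper embedding of the universal cover of $\Sigma$
onto an area minimizing plane $P\subset\HH^3$, and that distinct
translates of $P$ have no simple closed curve in common. Two distinct
minimal planes meet in a locally finite graph with no endpoints and no
isolated points. Therefore
\begin{equation}\label{eq:noncompact}
\text{for all $\gamma\in\Gamma$, every component of $P\cap\gamma P$ is
noncompact.}
\end{equation}

Put $X=f(\Sigma)$ and $\Pi=\pi_1(X)$. Since $f$ is analytic, $X$ is a
subcomplex of some triangulation of $M$. The injection
$\pi_1(\Sigma)\to\Gamma$ factors through $\Pi$, so we may regard $H$ as a
subgroup of $\Pi$ as well.

\begin{lem}\label{le:gen}
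The group $\Pi$ is generated by elements $s$ with $H\cap sHs^{-1}\neq 1$.
Consequently, if $\phi\colon\Pi\to Q$ is a homomorphism which is
injective on $H$, then
\begin{enumerate}
\item whenever $Q$ acts on a tree with trivial edge stabilizers,
$\phi(\Pi)$ fixes a vertex;
\item if $\phi$ is onto, and $V$ is a $Q$--module in which no nontrivial
element of $\phi(H)$ fixes a nonzero vector, then the restriction
$H^1(Q,V)\to H^1(H,V)$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tilde X$ be the universal cover of $X$. The map $f$ lifts to an
$H$--equivariant map from the universal cover of $\Sigma$ to $\tilde X$.
Its image $\tilde P$ is carried homeomorphically onto $P$ by the natural
map $\tilde X\to\HH^3$. The translates of $\tilde P$ form a locally
finite closed cover of the connected space $\tilde X$. So $\Pi$ is
generated by those $s$ for which $\tilde P\cap s\tilde P$ is nonempty.

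Fix such an $s$, with image $\gamma\in\Gamma$, and a point $z$ of
$\tilde P\cap s\tilde P$. The component of $P\cap\gamma P$ containing the
image of $z$ has one lift inside $\tilde P$ and one inside $s\tilde P$.
These lifts agree at $z$, hence everywhere. By \eqref{eq:noncompact},
$\tilde P\cap s\tilde P$ lies in no compact set.

Choose a compact $A\subset\tilde P$ with $HA=\tilde P$. Each point of
$\tilde P\cap s\tilde P$ lies in $hA\cap sh'A$ for some $h,h'\in H$, and
then $h^{-1}sh'$ belongs to the finite set of elements of $\Pi$ that move
$A$ to meet itself. Infinitely many $h$ must occur. So
$h_1^{-1}sh_1'=h_2^{-1}sh_2'$ for some $h_1\neq h_2$, and $h_2h_1^{-1}$
is a nontrivial element of $H\cap sHs^{-1}$. This proves the first
assertion.

For (1), the group $H$ is freely indecomposable and not cyclic, so it
fixes a vertex $v$. If $s$ is one of our generators, a nontrivial element
of $\phi(H)$ fixes both $v$ and $\phi(s)v$. Edge stabilizers are trivial,
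so $\phi(s)v=v$.

For (2), a class in the kernel is represented by a cocycle $c$ which
vanishes on $\phi(H)$. Pull $c$ back to $\Pi$. If $s$ is one of our
generators, then $hs=sh'$ for some nontrivial $h,h'\in H$. The cocycle
identity gives $h\cdot c(s)=c(s)$, whence $c(s)=0$. Thus $c=0$.
\end{proof}

We shall twice simplify a compact submanifold $U\subset M$ by compressing
its boundary. As a measure of progress we use
\[
\kappa(U)=\sum_S\bigl(1+\mathrm{genus}(S)^2\bigr),
\]
the sum being over the components $S$ of $\partial U$. This decreases
when $\partial U$ is compressed along an essential curve, and when a
component is discarded. Suppose that $U$ is connected and that $\pi_1(U)$
has nontrivial image in $\Gamma$. Then any sphere in $\partial U$ bounds
a ball on the side away from $U$, which can be added as a $3$--handle.

Suppose further that $\partial U$ contains no spheres and compresses to
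neither side. By the loop theorem, each component of $\partial U$ is then
incompressible in $M$, and $\pi_1(U)$ injects into $\Gamma$. Moreover $U$
is irreducible, since no ball in $M$ can contain a component of
$\partial U$.

\begin{prop}\label{pr:embed}
If $\Pi\to\Gamma$ is not surjective, then $M$ contains an incompressible
surface of genus at most $k$.
\end{prop}

\begin{proof}
Start with a regular neighborhood of $X$. Attach $2$--handles inside $M$
along essential curves, and $3$--handles, for as long as this is
possible. The process ends because $\kappa$ decreases. Call the result
$N$. Then $\pi_1(N)$ is a quotient of $\Pi$ into which $H$ injects. In
particular $N\neq M$, so $\partial N$ is nonempty.

We claim that $\partial N$ does not compress into $N$. Given a
compressing disk, apply Lemma~\ref{le:gen}(1) to the dual tree. We find
that the disk separates $N$ and that one of the two pieces is simply
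connected. But each piece has a boundary component of positive genus, and
so has positive first Betti number. This proves the claim. Hence
$\partial N$ is incompressible in $M$, the manifold $N$ is irreducible,
and $\pi_1(N)$ injects into $\Gamma$.

Suppose first that $f_*[\Sigma]\neq0$ in $H_2(N,\Z)$. Gabai
\cite[Corollary 6.18]{Gabai} proved that the Thurston norm is unchanged
if singular surfaces are allowed. So this class is represented by an
embedded surface whose nonspherical components have total Euler
characteristic at least $2-2k$. Compress this surface in $N$ as far as
possible and discard the spheres, which bound balls. What remains is
nonempty. Any component of it has genus at most $k$ and is incompressible
in $N$, hence in $M$.

Now suppose that $f_*[\Sigma]=0$ in $H_2(N,\Z)$. Oriented bordism and
homology agree in degree $2$. So $f$ extends to a map $W\to N$, where $W$
is a compact oriented $3$--manifold with boundary $\Sigma$. Lift $\Gamma$
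to $\SL_2(\C)$, as is possible by \cite{Culler}, and let $V=\C^2$. This
module is self-dual. No nontrivial element of $\Gamma$ fixes a nonzero
vector, because all such elements are loxodromic. It follows that
$H^0(\Sigma,V)=H^2(\Sigma,V)=0$, and so $\dim H^1(\Sigma,V)=4k-4$. In the
exact sequence
\[
H^1(W,V)\longrightarrow H^1(\Sigma,V)\longrightarrow H^2(W,\Sigma;V)
\]
the two maps are dual to one another, so each has rank $2k-2$. The
restriction $H^1(N,V)\to H^1(\Sigma,V)$ factors through $H^1(W,V)$, and
it is injective by Lemma~\ref{le:gen}(2). Therefore
$\dim H^1(N,V)\leq 2k-2$. Since $H^0(N,V)=H^3(N,V)=0$, we obtain
\[
-\chi(\partial N)=-2\chi(N)=\dim H^1(N,V)-\dim H^2(N,V)\leq 2k-2.
\]
There are no spheres in $\partial N$, so each of its components has genus
at most $k$.
\end{proof}

In the remaining case we bound the Heegaard genus. Nothing limits the
number of double curves and triple points of $f$, so a regular
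neighborhood of $X$ is of no use. We thicken $X$ to a definite scale
instead.

\begin{lem}\label{le:handles}
There is an absolute constant $C$ such that $X$ lies in a compact
connected submanifold $U_0\subset M$ having a handle decomposition with
at most $Ck$ handles.
\end{lem}

\begin{proof}
In this proof ``bounded'' means bounded by an absolute constant. Fix a
Margulis constant $\mu$. The points of $M$ lying on an essential loop of
length less than $\mu$ form a disjoint union of open metric tubes about
closed geodesics. Call such a tube \emph{deep} if its core has length
less than $\mu/2$, and let $M_0$ be the complement of the deep tubes.
Every essential loop through a point of $M_0$ has length at least
$\mu/2$. The length of the shortest essential loop at a point is a
$2$--Lipschitz function, so the cores of the deep tubes are at distance
at least $\mu/4$ from $M_0$. Put $\epsilon=\mu/10$. Closed balls of
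radius $\epsilon$ centered in $M_0$ are then embedded, and they miss
these cores.

Let $x_1,\dots,x_m$ be a maximal $\epsilon$--separated subset of
$X\cap M_0$, and let $B_i$ be the open ball of radius $\epsilon$ about
$x_i$. The concentric balls of radius $\epsilon/2$ are disjoint. By the
monotonicity formula, the minimal surface $f$ has area at least
$\pi\epsilon^2/4$ in each of them. Hence
\[
m\leq 16(k-1)/\epsilon^2 .
\]
Let $T_1,\dots,T_l$ be the deep tubes which meet $X$. The $B_i$ and the
$T_j$ together cover $X$.

A lift $\tilde B_i\subset\HH^3$ of $B_i$, with center $\tilde x_i$, meets
a bounded number of lifts of the balls and tubes. For the balls, this
holds because their lifted centers are $\epsilon$--separated. If a lifted
tube meets $\tilde B_i$, then some nontrivial element of its stabilizer
moves $\tilde x_i$ by less than $\mu+2\epsilon$. Different lifted tubes
give different elements, and the orbit of $\tilde x_i$ is
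$\mu/2$--separated, so their number is bounded too. Now $X$ is connected
and lies in no tube, so each $T_j$ meets some $B_i$. Thus $l/m$ is
bounded.

Let $\gamma_j$ be the core of $T_j$ and $r_j$ its radius. Define
\begin{align*}
u_i(x)&=\bigl(\cosh\epsilon-\cosh d(x,x_i)\bigr)^3 &&\text{on } B_i,\\
v_j(x)&=\bigl(\sinh^2r_j-\sinh^2d(x,\gamma_j)\bigr)^3 &&\text{on } T_j,
\end{align*}
and extend these by zero to $C^2$ functions on $M$. View $\HH^3$ as a
hyperboloid in $\R^4$. Then on lifts of $B_i$ and $T_j$ the functions
$u_i$ and $v_j$ are polynomials, of degrees $3$ and $6$. For each $i$,
choose a linear function $\lambda_i$ on $\R^4$ which is positive on the
closure of $\tilde B_i$, and regard it as a function on $B_i$. Set
\[
F=\sum_i\lambda_iu_i+\sum_jv_j .
\]
This function is positive on the union of the $B_i$ and $T_j$, and zero
elsewhere.

As $\lambda_i$ varies, the differential of $\lambda_iu_i$ at any given
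point of $B_i$ sweeps out an open subset of the cotangent space. By
Sard's theorem we may therefore choose the $\lambda_i$ so that all
critical points of $F$ in $\bigcup B_i$ are nondegenerate. At a point of
$\tilde B_i$, the lift of $F$ has the same $2$--jet as the polynomial
obtained by adding those terms which are positive at the point. For each
$i$, only a bounded number of polynomials arise in this way, all of
degree at most $6$. By B\'ezout's theorem, each has a bounded number of
nondegenerate critical points on the hyperboloid. So $F$ has a bounded
number of critical points in each $B_i$.

The only other critical points with $F>0$ are those of the cores
$\gamma_j$. Each core is a nondegenerate circle of local maxima, and a
small perturbation near it replaces it by two nondegenerate critical
points. Now choose a regular value $t>0$ smaller than the minimum of $F$
on $X$. By Morse theory, the number of handles needed to build
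$\{F\geq t\}$ is at most a bounded multiple of $m+l$. Take $U_0$ to be
the component containing $X$.
\end{proof}

\begin{prop}\label{pr:genus}
If $\Pi\to\Gamma$ is surjective, then $g(M)\leq Ck$.
\end{prop}

\begin{proof}
For a compact connected orientable $3$--manifold $U$, let $\tau(U)$ be
the least genus of a handlebody from which $U$ can be obtained by
attaching $2$--handles and $3$--handles. Thus $\tau(M)=g(M)$, and
$\tau(U_0)\leq Ck$. Attaching a $2$--handle or a $3$--handle does not
increase $\tau$.

Nor does cutting along a disk. Suppose that $\partial U$ contains no
spheres and that $D$ is a compressing disk for $\partial U$ in $U$. By
Haken's lemma, in the form given by Casson--Gordon \cite{CG} and
sharpened by Scharlemann \cite{Sch}, any Heegaard surface of $U$ can be
isotoped to meet $D$ in a single circle. Cutting it along that circle and
capping off, we see that each component $U'$ of $U$ cut along $D$ has
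$\tau(U')\leq\tau(U)$.

Consider pairs $(U,\phi)$ in which $U\subset M$ is a compact connected
submanifold with $\tau(U)\leq Ck$, and $\phi\colon\Pi\to\pi_1(U)$ is a
homomorphism whose composite with $\pi_1(U)\to\Gamma$ is surjective and
is injective on $H$. The submanifold $U_0$ gives such a pair. Choose one
with $\kappa(U)$ minimal.

Then $\partial U$ contains no sphere, and does not compress to the
outside, since otherwise we could attach a handle. Suppose that it
compresses to the inside along a disk $D$. By Lemma~\ref{le:gen}(1), a
conjugate of $\phi(\Pi)$ lies in $\pi_1(U')$, for some component $U'$ of
$U$ cut along $D$. This gives a pair with $\kappa(U')<\kappa(U)$,
contrary to our choice.

So $U$ is irreducible and $\pi_1(U)\to\Gamma$ is injective, hence an
isomorphism. In particular $U$ is aspherical, and
$H_3(U,\Z)=H_3(\Gamma,\Z)\neq0$. Therefore $\partial U$ is empty, $U=M$,
and $g(M)=\tau(U)\leq Ck$.
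\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
If $M$ is hyperbolic, then $k\geq2$, and one of
Propositions~\ref{pr:embed} and~\ref{pr:genus} applies. Otherwise we
appeal to geometrization. Since $\pi_1(M)$ is infinite, either $M$
contains an incompressible torus, or it is Seifert fibered over the
sphere with three exceptional fibers. In the latter case $g(M)\leq2$.
\end{proof}

We turn to applications, keeping the constant $C$ of
Theorem~\ref{th:main}. The first replaces the surface group by an
arbitrary subgroup of infinite index.

\begin{cor}\label{co:free}
Let $M$ be a closed orientable hyperbolic $3$--manifold, and let
$r<g(M)/C$. If $\pi_1(M)$ has a nonfree subgroup of infinite index
generated by $r$ elements, then $M$ contains an incompressible surface of
genus at most $r$. In particular, if $M$ is not Haken, then every
subgroup of infinite index generated by fewer than $g(M)/C$ elements is
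free.
\end{cor}

\begin{proof}
By Grushko's theorem we may take the subgroup to be freely indecomposable
and noncyclic. The corresponding cover of $M$ has a compact core
\cite{Scott}, whose spherical boundary components we fill in. The
boundary of the core is nonempty because the cover is noncompact, and it
is incompressible because the subgroup does not split. The genera of its
components add up to at most the first Betti number of the core, which is
at most $r$. So $\pi_1(M)$ contains a surface group of genus at most $r$,
and Theorem~\ref{th:main} applies.
\end{proof}

To use the theorem in families of covers one needs a lower bound for the
Heegaard genus. Lackenby \cite{Lac} supplies one in terms of the Cheeger
constant $h(M)$ of a closed orientable hyperbolic $3$--manifold:
\begin{equation}\label{eq:cheeger}
g(M)-1\geq\frac{h(M)\vol(M)}{8\pi}.
\end{equation}

\begin{cor}\label{co:cong}
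There is an absolute constant $c>0$ with the following property. Let $M$
be a closed orientable congruence arithmetic hyperbolic $3$--manifold. If
$\pi_1(M)$ contains a surface group of genus $k$, where
$2\leq k\leq c\vol(M)$, then $M$ contains an incompressible surface of
genus at most $k$.
\end{cor}

\begin{proof}
The first nonzero eigenvalue of the Laplacian on $M$ is at least $3/4$
(see Burger--Sarnak \cite{BS}). By Buser's inequality \cite{Buser},
$h(M)$ is therefore bounded below by an absolute constant. Now combine
\eqref{eq:cheeger} with Theorem~\ref{th:main}.
\end{proof}

Belolipetsky \cite{Bel} studies the least genus of a surface subgroup in
congruence covers. He bounds it below by roughly the cube root of the
volume, and gives families in which it is far smaller than the Heegaard
genus. Corollary~\ref{co:cong} shows that in those families the least
genus is eventually attained by an embedded surface. It also shows that
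in a non-Haken congruence manifold the least genus is at least linear in
the volume.

Next let $M=\HH^3/\Gamma$, let $\Gamma_1\supset\Gamma_2\supset\cdots$ be
normal subgroups of finite index in $\Gamma$, and put
$M_n=\HH^3/\Gamma_n$ and $G=\varprojlim\Gamma/\Gamma_n$. The hypothesis
on Heegaard genus in the next statement holds, by \eqref{eq:cheeger},
whenever the Cheeger constants of the $M_n$ are bounded below. This
includes all congruence towers over an arithmetic manifold, among them
the $3$--adic analytic tower of \cite{BE}.

\begin{cor}\label{co:tower}
Suppose that $g(M_n)-1\geq\delta\,[\Gamma:\Gamma_n]$ for some $\delta>0$
and all $n$. If no $M_n$ is Haken, then every surface subgroup
$H\subset\Gamma$ of genus $k$ has open closure in $G$, of index at most
$Ck/\delta$.
\end{cor}

\begin{proof}
Let $M'=\HH^3/H\Gamma_n$. This manifold is covered by $M_n$, so it is not
Haken, and Theorem~\ref{th:main} gives $g(M')\leq Ck$. Lifting a Heegaard
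splitting of $M'$ to $M_n$, we find
\[
\delta\,[\Gamma:\Gamma_n]\leq g(M_n)-1\leq Ck\,[H\Gamma_n:\Gamma_n].
\]
So $[\Gamma:H\Gamma_n]\leq Ck/\delta$ for every $n$.
\end{proof}

The idea of producing Haken covers from finite-index subgroups which
contain a fixed surface group goes back to Long's work on engulfing
\cite{Long}. The linear bound allows the surface to grow with the cover,
as it does in our last application. Here $M$ need not be arithmetic. For
a prime $\p$ of the trace field, with residue field $\F_q$, we write
$\Gamma_0(\p)$ for the stabilizer in $\Gamma$ of a point of
$\mathbb{P}^1(\F_q)$. This makes sense for all but finitely many $\p$.

\begin{cor}\label{co:gamma0}
Let $M=\HH^3/\Gamma$ be a closed orientable hyperbolic $3$--manifold
whose trace field $K$ equals its invariant trace field. Suppose that
$\Gamma$ contains a Fuchsian surface group $H$, with trace field
$K_0\subset K$. Then for all but finitely many primes $\p$ of $K$ of
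residue degree greater than $1$ over $K_0$, the manifold
$\HH^3/\Gamma_0(\p)$ contains an incompressible surface of genus
$O(\sqrt q)$.
\end{cor}

\begin{proof}
Lift $\Gamma$ to $\SL_2(\C)$, and discard finitely many $\p$. By strong
approximation \cite{Weis}, $\Gamma$ then surjects onto $\SL_2(\F_q)$, so
$\Gamma_0(\p)$ has index $q+1$. By Salehi Golsefidy--Varj\'u \cite{SGV},
the Cayley graphs of these quotients, with respect to a fixed generating
set of $\Gamma$, form an expander family. The covers
$\HH^3/\Gamma_0(\p)$ therefore have Cheeger constants bounded below. By
\eqref{eq:cheeger}, their Heegaard genus is at least a constant times
$q$.

Let $\F_{q_0}$ be the residue field of $\p\cap K_0$, so that
$q_0\leq\sqrt q$. For all but finitely many $\p$, the image of $H$ in
$\SL_2(\F_q)$ is absolutely irreducible. Its traces lie in $\F_{q_0}$, so
it is conjugate under $\mathrm{GL}_2(\F_q)$ into $\SL_2(\F_{q_0})$. Hence
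$H$ has an orbit of size at most $q_0+1$ on $\mathbb{P}^1(\F_q)$, and a
subgroup of index at most $q_0+1$ in $H$ is conjugate into
$\Gamma_0(\p)$. This is a surface group of genus $O(\sqrt q)$. When $q$
is large, the second alternative of Theorem~\ref{th:main} is impossible.
\end{proof}

\begin{rem}
The constant $C$ comes only from Lemma~\ref{le:handles}, and we have made
no attempt to compute it. We do not know whether the bound $Ck$ has the
right order of growth. By Corollary~\ref{co:tower}, a congruence tower
which never becomes Haken would have to satisfy a strong form of strong
approximation: each surface subgroup would be open in the Galois group of
the tower, of index at most linear in its genus. It would be interesting
to know whether this linear bound holds in the pro--$p$ towers attached
to primes of degree one, where the argument of
Corollary~\ref{co:gamma0} does not apply.
\end{rem}

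\begin{thebibliography}{99}

\bibitem{Agol} I Agol, \emph{The virtual Haken conjecture}, Doc. Math. 18
(2013) 1045--1087.

\bibitem{ACS} I Agol, M Culler, P\,B Shalen, \emph{Singular surfaces, mod
2 homology, and hyperbolic volume, I}, Trans. Amer. Math. Soc. 362 (2010)
3463--3498.

\bibitem{Bel} M Belolipetsky, \emph{On 2--systoles of hyperbolic
3--manifolds}, Geom. Funct. Anal. 23 (2013) 813--827.

\bibitem{BE} N Boston, J\,S Ellenberg, \emph{Pro--$p$ groups and towers
of rational homology spheres}, Geom. Topol. 10 (2006) 331--334.

\bibitem{BS} M Burger, P Sarnak, \emph{Ramanujan duals II}, Invent. Math.
106 (1991) 1--11.

\bibitem{Buser} P Buser, \emph{A note on the isoperimetric constant},
Ann. Sci. \'Ecole Norm. Sup. 15 (1982) 213--230.

\bibitem{CD} F Calegari, N\,M Dunfield, \emph{Automorphic forms and
rational homology 3--spheres}, Geom. Topol. 10 (2006) 295--329.

\bibitem{CG} A\,J Casson, C\,McA Gordon, \emph{Reducing Heegaard
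splittings}, Topology Appl. 27 (1987) 275--283.

\bibitem{Culler} M Culler, \emph{Lifting representations to covering
groups}, Adv. Math. 59 (1986) 64--70.

\bibitem{CS} M Culler, P\,B Shalen, \emph{Singular surfaces, mod 2
homology, and hyperbolic volume, II}, Topology Appl. 158 (2011) 118--131.

\bibitem{FHS} M Freedman, J Hass, P Scott, \emph{Least area
incompressible surfaces in 3--manifolds}, Invent. Math. 71 (1983)
609--642.

\bibitem{Gabai} D Gabai, \emph{Foliations and the topology of
3--manifolds}, J. Differential Geom. 18 (1983) 445--503.

\bibitem{KM} J Kahn, V Markovic, \emph{Immersing almost geodesic surfaces
in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012)
1127--1190.

\bibitem{Kirby} R Kirby (editor), \emph{Problems in low-dimensional
topology}, from: Geometric topology (Athens, GA, 1993), Amer. Math. Soc.
(1997) 35--473.

\bibitem{Lac} M Lackenby, \emph{Heegaard splittings, the virtually Haken
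conjecture and property $(\tau)$}, Invent. Math. 164 (2006) 317--359.

\bibitem{Long} D\,D Long, \emph{Engulfing and subgroup separability for
hyperbolic groups}, Trans. Amer. Math. Soc. 308 (1988) 849--859.

\bibitem{PT} J Peterson, A Thom, \emph{Group cocycles and the ring of
affiliated operators}, Invent. Math. 185 (2011) 561--592.

\bibitem{SGV} A Salehi Golsefidy, P\,P Varj\'u, \emph{Expansion in
perfect groups}, Geom. Funct. Anal. 22 (2012) 1832--1891.

\bibitem{Sch} M Scharlemann, \emph{A strong Haken theorem}, Algebr. Geom.
Topol. 24 (2024) 717--753.

\bibitem{SY} R Schoen, S-T Yau, \emph{Existence of incompressible minimal
surfaces and the topology of three dimensional manifolds with
non-negative scalar curvature}, Ann. of Math. 110 (1979) 127--142.

\bibitem{Scott} G\,P Scott, \emph{Compact submanifolds of 3--manifolds},
J. London Math. Soc. 7 (1973) 246--250.

\bibitem{Weis} B Weisfeiler, \emph{Strong approximation for Zariski-dense
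subgroups of semi-simple algebraic groups}, Ann. of Math. 120 (1984)
271--315.

\end{thebibliography}

\end{document}
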